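# Stability conditions, cluster varieties and Riemann–Hilbert problems for all ADE quivers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Q$ be any ADE quiver. We prove that the space of stability conditions on its CY$_3$ category is the universal cover of $\mathfrak h_{\rm reg}/W$, with central charges given by twisted periods. We prove that the log cluster space of Bridgeland and Ruddat is canonically biholomorphic to $\mathfrak h/W\cong\mathbb C^n$. We then solve the Donaldson–Thomas Riemann–Hilbert problem of $Q$ for every stability condition and every constant term. The proofs are uniform in the type.

## 1. Results

### 1.1 Setting

Let $Q$ have $n$ vertices, CY$_3$ category $\mathcal D$, spherical twist group $\mathrm{Br}$ and cluster Poisson variety $\mathcal X$. Put $\mathcal S=\mathrm{Stab}(\mathcal D)/\mathrm{Br}$. An element $t\in\mathbb C$ acts on $\mathcal S$, multiplying central charges by $e^t$. For $R>0$ we write $R\sigma=(\log R)\cdot\sigma$.

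There are finitely many seeds. We identify a seed $s$ with its set of $n$ cluster variables, and write $v_{ij}$ for its exchange matrix and $X^s_j$ for its coordinates on $\mathcal X$. We use the following facts. The first three are from Bridgeland–Ruddat [BR], and the last is from Qiu–Woolf [QW, Theorem B].

**(F1)** For each seed $s$, the *log cluster space* $\mathcal L=\mathcal X_{>0}\times\mathcal X_{\rm trop}$ and the space $\overline{\mathcal S}=\mathcal X_{\rm trop}\times\mathcal X_{\rm trop}$ each have a homeomorphism $w^s$ onto $\mathbb C^s$. Under a mutation $s\to s'$ replacing $i$ by $i'$, real and imaginary parts each transform by
$$x'_{i'}=-x_i,\qquad x'_j=x_j+[v_{ij}]_+x_i+v_{ij}\,\mu(x_i).\tag{1}$$
Here $\mu(x)=\log(1+e^{-x})$ for real parts on $\mathcal L$, and $\mu(x)=\max(0,-x)$ otherwise.

Both spaces are tiled by the cells $C_s=\{\operatorname{Im}w^s\ge0\}$, which come from a complete simplicial fan. The cells containing a point are connected through walls containing it. On a wall $\operatorname{Im}w_i=0$, formula (1) holds for the complex coordinates. For a cluster variable $\rho$, let $y_\rho$ be the continuous function equal to $\operatorname{Im}w^s_\rho$ on $C_s$ if $\rho\in s$, and to $0$ on the other cells.

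**(F2)** The formula $X_j^s=e^{w^s_j}$ on $C_s$ defines a local homeomorphism $\exp:\mathcal L\to\mathcal X$. This gives $\mathcal L$ its complex and Poisson structures.

**(F3)** We have $\mathcal S=\overline{\mathcal S}\setminus D$, where $D=\bigcup_{s,i}\{p\in C_s:w_i^s(p)=0\}$. (This restates [BR, §8.1], using sign coherence.) On $\mathcal S\cap C_s$ the $w^s_j$ are locally the central charges of the simple objects $S_j$ of a heart, and $v_{ij}=\chi(S_i,S_j)$. The finite cluster modular group acts on both spaces by permuting cells and coordinates. It has a central element $T$ which acts on $\mathcal S$ as $\pi i\in\mathbb C$.

**(F4)** $\mathrm{Stab}(\mathcal D)$ is contractible. The group $\mathrm{Br}$ is the Artin group of $Q$, and it acts freely.

Fix a reference seed, write $w$ for its coordinates, and put $|p|=|w(p)|$. Define a homeomorphism $j_R:\mathcal L\to\overline{\mathcal S}$ by $w(j_Rp)=w(p)/R$. The two functions $\mu$ differ by a bounded function. Hence $w^s(j_Rp)=w^s(p)/R+O(1/R)$ for every $s$.

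### 1.2 The Riemann–Hilbert problem

Let $\sigma$ be a stability condition with central charge $Z$. Put $\Gamma=K_0(\mathcal D)$ and $\langle\,,\rangle=\chi$. The twisted torus $\mathbb T$ consists of the maps $x:\Gamma\to\mathbb C^*$ with $x_{\alpha+\beta}=(-1)^{\langle\alpha,\beta\rangle}x_\alpha x_\beta$. Let $\xi_0\in\mathbb T$ take the value $-1$ on the simple objects of a heart. This condition is invariant under mutation.

A ray is *active* if it contains the central charge of a semistable object. For generic $\sigma$, each active ray carries one stable class $\gamma$, with BPS invariant $1$. Crossing it clockwise gives the birational map
$$x_\beta\mapsto x_\beta(1-x_\gamma)^{\langle\gamma,\beta\rangle}.\tag{2}$$
For a convex sector $\Sigma$ with non-active boundary, $\mathbb S(\Sigma)$ is the composite of these maps. By the wall-crossing formula, it is computed for arbitrary $\sigma$ by a small generic perturbation.

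Given $\xi\in\mathbb T$, Bridgeland's problem [B], in its meromorphic form [A, BM], is as follows. For each non-active ray $r$, find a meromorphic map $X_r$ to $\mathbb T$ from the open half-plane $\mathbb H_r$ centred on $r$, such that:

* **(RH1)** If $r_1,r_2$ bound $\Sigma$ in clockwise order, then $X_{r_2}=\mathbb S(\Sigma)\circ X_{r_1}$ on $\mathbb H_{r_1}\cap\mathbb H_{r_2}$.
* **(RH2)** $e^{Z(\gamma)/\epsilon}X_{r,\gamma}(\epsilon)\to\xi_\gamma$ as $\epsilon\to0$ in $\mathbb H_r$.
* **(RH3)** For some $k=k(\gamma,r)$, we have $|\epsilon|^{-k}<|X_{r,\gamma}(\epsilon)|<|\epsilon|^k$ for large $\epsilon\in\mathbb H_r$.

### 1.3 Previous results

The complex manifold $\mathcal S$ is known in types A and D through quadratic differentials (Bridgeland–Smith [BS], and Ikeda [I] in type A). In type E, Qiu and Woolf determined its homotopy type. The identification with $\mathfrak h_{\rm reg}/W$ by twisted periods is the CY$_3$ form of a conjecture stated by Ikeda and Qiu [IQ, Conjecture 10.14].

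Bridgeland and Ruddat prove $\mathcal L\cong\mathbb C^n$ in type A using the grafting theorem of Gupta and Mj, and indicate a similar result in type D. They propose solving the Riemann–Hilbert problem by constructing sections of a twistor space with fibres $\mathcal S$ and $\mathcal L$.

The Riemann–Hilbert problem has been treated for finite uncoupled BPS structures [B, Ba] and for $A_2$ [BM]. For quivers from surfaces, Allegretti [A] obtained (RH1) and (RH2) for generic $\sigma$ and a distinguished $\xi$, and also (RH3) for closed surfaces. The coupled cases rely on second-order differential equations and do not cover type E.

### 1.4 New results

Let $\mathfrak h$, $W$ and $h$ be the Cartan subalgebra, Weyl group and Coxeter number. Let $u_1,\dots,u_n$ be basic invariants, of degrees $d_i$, and put
$$\Delta_i=2d_i/(h+2)\in(0,2).$$
Let $t\in\mathbb C$ act on $\mathfrak h$ by $e^{2t/(h+2)}$, and hence on $\mathfrak h/W=\mathbb C^n$ by $u_i\mapsto e^{\Delta_it}u_i$.

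**Theorem A.** *There is a $\mathbb C$-equivariant biholomorphism $\mathcal S\cong\mathfrak h_{\rm reg}/W$, extending to a homeomorphism $\overline{\mathcal S}\cong\mathfrak h/W$. The central charges span the homogeneous solutions of degree $1+h/2$ of*
$$\partial_a\partial_bZ=\frac12\sum_{\alpha>0}\frac{\alpha(a)\alpha(b)}{\alpha}\,\partial_{\alpha^\vee}Z\qquad(a,b\in\mathfrak h).\tag{3}$$

These solutions are the twisted periods, with parameter $1/2$, of the simple singularity [Du]. We use Theorem A to identify $\overline{\mathcal S}$ with $\mathbb C^n$.

**Theorem B.** *There is a unique $T$-equivariant holomorphic map $G:\mathbb C^n\to\mathcal L$ such that $j_RG(R\sigma)\to\sigma$ locally uniformly on $\mathcal S$ as $R\to\infty$. It is a biholomorphism, it commutes with the cluster modular group, and it is Poisson on $\mathcal S$.*

In particular, $\exp\circ\,G$ is a canonical Poisson local biholomorphism $\mathcal S\to\mathcal X$.

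A *twistor curve* through $\sigma\in\mathcal S$ is a holomorphic map $f:\mathbb C\to\mathcal L$ such that $f(t+2\pi i)=T^2f(t)$ and $j_Rf(\log R+i\theta)\to i\theta\cdot\sigma$ as $R\to\infty$, locally uniformly in $\theta$. With $\epsilon=e^{-t}$, this is our formulation of the twistor sections proposed in [BR].

**Theorem C.** *Let $\sigma$ be any stability condition on $\mathcal D$.*

1. *The Riemann–Hilbert problem has a solution for every $\xi\in\mathbb T$.*
2. *The twistor curves through $\sigma$ are exactly the maps $f(t)=G(t\cdot u(e^{-t}))$, where $u:\mathbb C\to\mathbb C^n$ is entire and $u(0)=\sigma$. The cluster coordinates of $\exp f$ solve (RH1) and (RH2) with $\xi=\xi_0e^{-dZ(u'(0))}$.*
3. *Such a curve is bounded on $\operatorname{Re}t<0$ exactly when each $u_i$ is a polynomial of degree at most $\Delta_i$. In that case (RH3) holds.*

*Thus $G(t\cdot\sigma)$ is the only bounded twistor curve with $u'(0)=0$. It gives a canonical solution for $\xi=\xi_0$, coming from an entire curve in $\mathcal X$ that depends holomorphically on $\sigma$.*

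We do not claim that the solutions in part 1 are unique, and we do not construct a Joyce structure.

## 2. Preliminaries

We use Thullen's extension theorem in this form: a holomorphic function on the complement of a divisor that extends across a dense open subset of the divisor extends everywhere.

The forms $\bigwedge_j dw^s_j$ agree up to sign across walls. They give nowhere-zero holomorphic $n$-forms $\varpi$ on the simply connected manifolds $\mathcal L$ and $\mathrm{Stab}(\mathcal D)$. The latter descends to $\mathcal S$, since twists act on $\Gamma$ by transvections. Write $\mathrm{vol}=|\varpi|^2$.

On $\mathcal L$ and $\mathcal S$, the coordinates $w^s|_{C_s}$ extend holomorphically near each point of $C_s$. Since $|\mu'|\le1$, the coframes $dw^s$ of the cells through a point are uniformly comparable. Fix continuous Hermitian forms $\omega_0$ uniformly comparable to $i\sum_j dw_j^s\wedge d\bar w_j^s$ on each cell.

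**Lemma 1.** *The $\mathbb C$-action extends continuously to $\overline{\mathcal S}$, by maps that are Lipschitz in the coordinates $w$.*

*Proof.* Real $t$ acts by scaling. For $|\theta|\le\pi$, the heart of $i\theta\cdot\sigma$ is one of finitely many tilts of the heart of $\sigma$. So $i\theta$ acts by a continuous selection from finitely many real-linear maps of uniformly bounded norm. It is therefore uniformly Lipschitz on segments avoiding $D$. Generic segments avoid $D$, which is polyhedral of real codimension two. ∎

### Simple points

Call $p\in D$ *simple* if, for some $s$ and $i$, we have $w_i^s(p)=0$ and $\operatorname{Im}w^s_j(p)>0$ for $j\neq i$. Simple points are dense in $D$. Together with $\mathcal S$ they form an open set $\mathcal U\subset\overline{\mathcal S}$.

In either space, consider the open set $\{y_j>0\text{ for }j\in s\setminus i\}\subset C_s\cup C_{s'}$. Put $z=w_i^s$. Put $\tilde w_j=w^s_j$ on $C_s$ and $\tilde w_j=w^{s'}_j-[v_{ij}]_+z$ on $C_{s'}$. By (1), $\tilde w_j$ jumps by $v_{ij}\mu(z)$ as $z$ crosses the real axis downwards. Hence on $\overline{\mathcal S}$ the functions
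$$z,\qquad \zeta_j=\tilde w_j-\frac{v_{ij}}{2\pi i}z\log z\tag{4}$$
(with the principal logarithm) form a continuous chart. It is holomorphic off $D=\{z=0\}$, and $\varpi=\pm dz\wedge\bigwedge d\zeta_j$.

A positive loop around $z=0$ tilts twice at $S_i$, replacing it by $S_i[-2]=\mathrm{Tw}_{S_i}S_i$. So this meridian has monodromy $\mathrm{Tw}_{S_i}$. By the tilting formulae [BR, §9.1], the twists in the simples of any heart are conjugates of standard generators, and they generate $\mathrm{Br}$.

### Plurisubharmonic functions

**Lemma 2.**

(a) *On $\overline{\mathcal S}$ and on $\mathcal L$ there is a function $\varphi$, a positive definite quadratic form in the $y_\rho$, satisfying $i\partial\bar\partial\varphi\ge c\,\omega_0$ on $\mathcal S$ and on $\mathcal L$ respectively, with $c>0$.*

(b) *On $\mathcal L$ there is a smooth $\phi$ with $i\partial\bar\partial\phi\ge c\,\omega_0$ and $c|p|^2\le\phi(p)\le C(1+|p|^2)$. In particular, $\mathcal L$ is Stein.*

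*Proof.* (a) Consider positive weights $a_\rho$ such that, for every mutation,
$$a_i+a_{i'}>\max\Big(\sum_j[v_{ij}]_+a_j,\ \sum_j[-v_{ij}]_+a_j\Big).$$
This is the convexity condition of [HPS]. To satisfy it, let $M_\rho$ be the indecomposables of the cluster category [BMRRT], and take $a_\rho=\sum_\nu\dim\operatorname{Hom}(M_\nu,M_\rho)$. The inequality holds because the two exchange triangles do not split. Such weights therefore form a nonempty open cone.

Put $\psi_a=\sum a_\rho y_\rho\ge0$. On $C_s$ it is the restriction of a pluriharmonic function $\psi^s$. Near an interior point of a wall, $\psi^{s'}-\psi^s=\operatorname{Im}k(w_i)$, where $k$ is holomorphic and real on the real axis. Writing $q=-\mu'\in[0,1]$, we have there
$$k'=-a_i-a_{i'}+\sum_ja_j\big((1-q)[v_{ij}]_++q[-v_{ij}]_+\big)<0.$$
Thus $\psi_a=\max(\psi^s,\psi^{s'})$ locally, and this is plurisubharmonic (psh). The remaining faces have real codimension at least two, so they are removable for the locally Lipschitz function $\psi_a$.

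Now take $\varphi=\sum_a\psi_a^2$, with $a$ running over a basis contained in the cone. The inequality $i\partial\bar\partial\psi_a^2\ge2i\,\partial\psi_a\wedge\bar\partial\psi_a$ gives the claim.

(b) For $m\in\mathbb Z^n$ there is a function $\Theta_m$ on $\mathcal X$ that is a Laurent polynomial with nonnegative coefficients in every chart, and contains the monomial $X^m$ in the reference chart [FZ, GHKK]. Explicitly, with principal coefficients $\mathbf y$, multiply $\mathbf y^m$ by the cluster monomial of opposite degree. That monomial exists because the $g$-vector fan is complete.

Let $\Lambda=\log(1+\sum_{m=\pm e_j}\Theta_m)$, evaluated on the factor $\mathcal X_{>0}$ of $\mathcal L$. Then $\Lambda$ is comparable to $1+|\operatorname{Re}w|$. It is convex in $\operatorname{Re}w^s$ for every $s$, hence psh inside each cell. It is $C^1$ across walls, since the holomorphic transition (1) has real derivative there. So $\Lambda$ is psh. Apply Richberg's smoothing theorem [De] to $\varphi+\Lambda^2$. ∎

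## 3. Proof of Theorem A

We use induction on $n$, adding the following assertion.

$(*)$ *The map $w:\mathfrak h\to\mathbb C^n$, which is locally Lipschitz on $\mathfrak h_{\rm reg}$, has differential in $L^p_{\rm loc}(\mathfrak h)$ for all $p<\infty$.*

For $n=1$ take $w=x^2$. For disconnected quivers we use products. Let $n\ge2$ and $\overline{\mathcal S}^*=\overline{\mathcal S}\setminus\{0\}$.

We need an elementary observation.

**(R)** *If a complex representation of a simply-laced Weyl group sends the simple reflections to reflections with independent roots, then it is the reflection representation plus a trivial one.*

Indeed, for an invariant Hermitian form the unit roots satisfy $|(a_i,a_j)|=\cos(\pi/m_{ij})$, where $m_{ij}\in\{2,3\}$. The diagram is a forest, so phases can be chosen to give the standard Gram matrix.

**Step 1: $\overline{\mathcal S}^*$ is a complex manifold.**
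Fix a cluster variable $\rho$. The seeds containing it form a finite type pattern of rank $n-1$ [FZ]. By induction its space $\overline{\mathcal S}_\rho$ is $\mathfrak h_\rho/W_\rho$.

On $U_\rho=\{y_\rho>0\}$, forgetting $w_\rho$ gives a map $\mathrm{pr}$ to $\overline{\mathcal S}_\rho$. Fix $s\ni\rho$ and put $b=\operatorname{Re}w^s_\rho+iy_\rho$. By (1), $(\mathrm{pr},b)$ is a bi-Lipschitz homeomorphism onto the product of $\overline{\mathcal S}_\rho$ with the upper half-plane. Also $\mathcal S\cap U_\rho=\mathrm{pr}^{-1}\mathcal S_\rho$.

Locally on this last set, $b$ differs from a central charge by a piecewise linear function of $\mathrm{pr}$ with uniformly bounded slopes. Hence $\bar\partial b=\mathrm{pr}^*\eta$ for a $\bar\partial$-closed form $\eta$ on $\mathcal S_\rho$. By $(*)$, its pullback to $\mathfrak h_\rho$ is in every $L^p_{\rm loc}$. It remains closed across the root hyperplanes, since these admit cutoffs with gradients tending to $0$ in $L^2_{\rm loc}$.

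Solve $\bar\partial g=\eta$ on $\mathfrak h_\rho$ and average over $W_\rho$. By elliptic regularity, $g$ lies in every $W^{1,p}_{\rm loc}$, so it is continuous. Then
$$(\mathrm{pr},\,b-g):U_\rho\to\mathfrak h_\rho/W_\rho\times\mathbb C\tag{5}$$
is an open embedding, holomorphic on $\mathcal S$.

The sets $U_\rho$ and their rotations cover $\overline{\mathcal S}^*$. Indeed, a nonzero real point has $w^s\ge0$ for some $s$, and its rotation by $\pi/2$ has coordinates $iw^s$. By Riemann's extension theorem, the charts (4), (5) and their rotations are holomorphically compatible.

**Step 2: a smooth $W$-cover.**
Let $\mathrm{PBr}=\ker(\mathrm{Br}\to W)$ and $Y^\circ=\mathrm{Stab}(\mathcal D)/\mathrm{PBr}$. Extend $Y^\circ\to\mathcal S$ to a normal finite branched cover $Y\to\overline{\mathcal S}^*$.

The group $\pi_1(\mathcal S\cap U_\rho)$ is the Artin group of $W_\rho$. Meridians map to reflections in $W$, so we obtain a homomorphism $W_\rho\to W$. Its image contains $n-1$ of the $n$ generating reflections attached to a heart, so it has rank at least $n-1$. By (R) the homomorphism is injective. Thus, over the chart (5), $Y$ is a union of open subsets of $\mathfrak h_\rho\times\mathbb C$.

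In particular $Y$ is smooth, and no point of $Y$ is fixed by all of $W$. For a reflection $r\in W$, let $H_r$ be the union of the components of $Y\setminus Y^\circ$ that it fixes pointwise. The meridians in $Y$ are the conjugates of the squared twists. These generate $\mathrm{PBr}$, so $Y$ is simply connected.

**Step 3: a $\mathbb C^*$-action.**
We recall the standard computation of the centre's action. Take $Q$ bipartite, with $\operatorname{Ext}^1(S_i,S_j)\ne0$ only for $i\in I_+$ and $j\in I_-$. Let $c_\pm$ be the product of the twists in $I_\pm$, and let $\mathbf c=c_+c_-$.

Tilting at all of $I_+$ replaces $S_i$ by $S_i[-1]=c_+S_i[1]$ and $S_j$ by $c_+S_j$. It also exchanges the roles of $I_\pm$. Two such rounds therefore send every simple $S$ to $\mathbf cS[1]$. The bipartite maximal green sequence consists of $h$ rounds, so $2h$ rounds send $S$ to $S[-2]$. Hence $\mathbf c^h$ acts on $\mathrm{Stab}(\mathcal D)$ as $[-h-2]$, that is, as $t=\pi i(h+2)$.

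It follows that $\lambda=e^{2t/(h+2)}$ gives a $\mathbb C^*$-action on $Y$. The action is proper, and its quotient $B$ is a compact normal complex space. Its orbit loop in $Y^\circ$ is the full twist $\mathbf c^h$.

Let $\mathrm{lk}_r:\mathrm{PBr}=\pi_1(\mathfrak h_{\rm reg})\to\mathbb Z$ be the winding number of the root of $r$. It equals $1$ on the orbit loop and on meridians of $H_r$. It vanishes on the other meridians.

**Step 4: construction of the roots.**
Average the function $\varphi$ of Lemma 2 over $|\lambda|=1$. The result $\bar\varphi$ is positive, continuous and psh on $Y$, and strictly psh on $Y^\circ$. It satisfies $\bar\varphi(\lambda y)=|\lambda|^{h+2}\bar\varphi(y)$. So $|e^k|\bar\varphi$ is psh for every local holomorphic function $k$, which means that $\log\bar\varphi$ is psh. The absolutely continuous part of $i\partial\bar\partial\log\bar\varphi$ has rank at least $n-1$ almost everywhere.

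The quotient of $Y$ by a suitable finite subgroup of $\mathbb C^*$ is a principal bundle over $B$. A power of $\bar\varphi$ defines a metric on the associated line bundle. Its dual, pulled back to a resolution of $B$, has curvature current $\Xi\ge0$ with $\int\Xi_{\rm ac}^{n-1}>0$. By Popovici's criterion [P, Theorem 1.3], such a line bundle is big. So $B$ is Moishezon.

Resolving $Y\times_{\mathbb C^*}\mathbb P^1$ gives a smooth Moishezon compactification $\bar Y$ of $Y$. It is simply connected, so $H^1(\bar Y,\mathcal O)=0$.

The residue divisor of $\mathrm{lk}_r\in H^1(Y^\circ,\mathbb Z)$ has zero class in $H^2(\bar Y,\mathbb Z)$. It is therefore the divisor of a meromorphic function $\alpha_r$ with winding class $\mathrm{lk}_r$. On $Y$, the function $\alpha_r$ is holomorphic with divisor $H_r$. The ratio $\lambda^*\alpha_r/\alpha_r$ has zero winding class, so it is constant on $\bar Y$. Evaluating the winding number on an orbit gives
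$$\alpha_r(\lambda y)=\lambda\,\alpha_r(y).$$

**Step 5: the roots are coordinates.**
Let $\alpha=(\alpha_1,\dots,\alpha_n)$ correspond to the simple reflections. No point is fixed by $W$, so $\alpha$ maps $Y$ to $\mathbb C^n\setminus0$. It is proper by homogeneity.

By (4), $\varpi$ vanishes simply along each $H_r$ above the simple points. So $\varpi/\prod_r\alpha_r$ is holomorphic and nowhere zero on $Y$. Its weight is $n(h+2)/2-nh/2=n$. The ratio of $d\alpha_1\wedge\dots\wedge d\alpha_n$ to this form thus descends to $B$, and is constant.

The constant is nonzero. To see this, take a point with $\mathfrak h_\rho$-coordinate $0$, where $\rho$ is the $n$th initial variable. There $\alpha_1,\dots,\alpha_{n-1}$ cut out transverse hyperplanes, while $d\alpha_n\neq0$ along the orbit.

So $\alpha$ is a connected covering of $\mathbb C^n\setminus0$, and hence an isomorphism. The group $W$ commutes with scalars, so it acts linearly. By (R), $Y=\mathfrak h\setminus0$. This gives $\overline{\mathcal S}\cong\mathfrak h/W$ and $\mathcal S\cong\mathfrak h_{\rm reg}/W$.

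Assertion $(*)$ holds away from $0$ by (5) and Lemma 1. It holds at $0$ because $w$ is homogeneous of degree $1+h/2\ge1$.

**Step 6: the periods.**
Let $\nabla$ be the connection with $\nabla dZ=0$. In (4), write $z=x^2$. Then $\nabla dx=-dx^{\otimes2}/x$, and $\nabla d\zeta_j$ is holomorphic. Along $x=0$, the vector $\partial_x$ spans the $(-1)$-eigenspace of the reflection. Hence, for a linear function $g$ on $\mathfrak h$, the tensor
$$\nabla dg+\frac12\sum_{\alpha>0}g(\alpha^\vee)\frac{d\alpha^{\otimes2}}{\alpha}$$
is holomorphic. Its coefficients have degree $-1$, so it vanishes. Thus $\nabla dZ=0$ is equation (3). ∎

## 4. Charts at infinity

A *model chart* on an open set $V\subset\mathcal U$ is a family of holomorphic open embeddings $\Phi_R:V\to\mathcal L$, for large $R$, such that
$$j_R\Phi_R\to\mathrm{id}\ \text{ uniformly},\qquad \Phi_R^*\mathrm{vol}=R^{2n}\,\mathrm{vol}.$$
By degree theory, $\Phi_R(V)\supset j_R^{-1}(K)$ for compact $K\subset V$ and large $R$. So the transition maps between model charts tend to the identity locally uniformly, with all derivatives.

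**Lemma 3.** *Model charts cover $\mathcal U$. Near $\sigma_0\in\mathcal S$ one can take $\Phi_R(\sigma)=\Phi(R\sigma)$, where $\Phi$ is a Poisson embedding of a cone $\hat V=\bigcup_{R>R_0}RV$ and*
$$\Phi(\sigma)\in C_s\ \Longrightarrow\ w^s(\Phi(\sigma))=w^s(\sigma)+O(e^{-c|\sigma|}).\tag{6}$$

We call such a $\Phi$ a *conical chart*. By (6), transitions between conical charts are exponentially close to the identity.

*Proof.* At a simple point, let $\kappa$ be the Cauchy transform of $\log(1+e^{-|x|})$ along $\mathbb R$. It is bounded, and continuous up to the axis from each side. By the Plemelj formula, the functions
$$\frac zR,\qquad \frac{\tilde w_j+v_{ij}\kappa(z)}R-\frac{v_{ij}}{2\pi i}\,\frac zR\log\frac zR$$
on $\mathcal L$ are continuous across the wall. They are therefore holomorphic coordinates. Equating them with (4) gives a model chart.

Now let $\sigma_0\in\mathcal S$ and $I=\{s:\sigma_0\in C_s\}$. Let $V$ be a small ball about $\sigma_0$ in central charge coordinates. For $s\in I$, let $z^s$ be the linear coordinates on $\hat V$ that extend $w^s|_{C_s}$.

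If $s,s'\in I$ differ by mutation at $i$, then $z_i^s(\sigma_0)$ is real and nonzero. So $|\operatorname{Re}z_i^s|\ge c|\sigma|$ on $\hat V$. In this region, the gluing map (1) of $\mathcal L$ continues holomorphically, and differs from the linear map $z^s\mapsto z^{s'}$ by $O(e^{-c|\sigma|})$.

Fix $s_0\in I$. Starting from $z^{s_0}$ and composing these continuations, we get embeddings
$$\tilde z^s=z^s+O(e^{-c|\sigma|})\qquad(s\in I).\tag{7}$$
Their exponentials are the cluster coordinates of a single point of $\mathcal X$. They do not depend on the chosen mutation paths, since two choices are close and have equal exponentials.

Let $N$ be the union over $s\in I$ of the sets $\{p\in C_s\subset\mathcal L:w^s(p)\in\tilde z^s(\hat V)\}$. It meets only cells from $I$. The maps $(\tilde z^s)^{-1}w^s$ agree on walls. So $N$ is open, and they glue to a proper map $N\to\hat V$.

By (F2) this map is a local biholomorphism preserving volume and Poisson structure. It has degree one, since a point deep inside $C_{s_0}$ has exactly one preimage. Its inverse is $\Phi$, and (7) gives (6). ∎

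The next lemma is the Ramis–Sibuya argument. Compare [KS] for its use in wall-crossing.

**Lemma 4.** *Let $f\in\mathcal O(\mathcal L)$ satisfy $f\circ T=e^{\pi i\Delta}f$. Suppose that $f\circ\Phi_R=O(R^{\Delta+1})$ locally uniformly in all conical charts. Then there is $f_\infty\in\mathcal O(\mathcal S)$ with*
$$R^{-\Delta}f\circ\Phi_R=f_\infty+O(R^{-2})$$
*locally uniformly in all conical charts.*

*Proof.* Fix $\sigma$, and consider the functions $e^{-\Delta t}f(\Phi(t\cdot\sigma))$ for the various conical charts $\Phi$. Replacing $t$ by $t+\pi i$ and $\Phi$ by $T\Phi T^{-1}$ leaves them unchanged. So they are holomorphic functions of $\eta=e^{-2t}$ on finitely many sectors covering a punctured disc. They are $O(|\eta|^{-1/2})$. By (6) and Cauchy's estimates, their differences are exponentially small.

Glue them with an angular partition of unity to get a function $k$. Then $\bar\partial k$ extends smoothly over $0$. Subtract a smooth solution of the same $\bar\partial$-equation. What remains is holomorphic and $O(|\eta|^{-1/2})$, so it extends over $0$. Hence $k=k(0)+O(\eta)$. All estimates are locally uniform in $\sigma$. ∎

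## 5. Proof of Theorem B

Write $P_r\subset\mathbb C^n$ for the polydisc $\max|u_i|<r$.

Choose linear coordinates in which the discriminant is monic in the last variable. Given a polydisc $P'\subset\mathbb C^{n-1}$, every sufficiently large disc $E$ satisfies
$$\bar P'\times\partial E\subset\mathcal S,\qquad \{b\}\times\bar E\subset\mathcal U\ \text{ for generic }b\in P'.\tag{8}$$
The second inclusion holds because $D\setminus\mathcal U$ is closed and nowhere dense in $D$. By the maximum principle, bounds and convergence for holomorphic functions pass from compact subsets of $\mathcal S$ to compact subsets of $\mathbb C^n$.

### Step 1: approximating polynomials

This step adapts the $L^2$ method of Donaldson and Sun [DS].

**Lemma 5.** *For each polynomial $p$ on $\mathbb C^n$ there are $p_R\in\mathcal O(\mathcal L)$ such that $p_R\circ\Phi_R\to p$ locally uniformly in all model charts, and $\sup_K|p_R|=O(R^n)$ for each compact $K\subset\mathcal L$.*

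*Proof.* The function $p$ has polynomial growth in $|w|$, and $D$ is polyhedral of real codimension two. Given $\delta>0$, logarithmic cutoffs therefore give $\chi\in C_c^\infty(\mathcal S)$ with
$$\int_{\mathcal S}\big(|1-\chi|^2+|d\chi|_{\omega_0}^2\big)|p|^2e^{-c|w|^2}\,\mathrm{vol}<\delta.$$
Take a finite partition of unity $\chi_a$ on $\operatorname{supp}\chi$, subordinate to conical charts. Put $g_R=\sum_a(\chi_a\chi p)\circ(\Phi^a_R)^{-1}$. Then $g_R\circ\Phi_R\to\chi p$ smoothly on compact sets in every model chart.

Apply Hörmander's theorem for $(n,1)$-forms [De] to $\bar\partial g_R\wedge\varpi$ on the Stein manifold $\mathcal L$. Use the weight $\phi/R^2$ and the Kähler form $\omega_R=i\partial\bar\partial\phi/R^2$. We obtain $e_R$ with $\bar\partial e_R=\bar\partial g_R$ and
$$R^{-2n}\int|e_R|^2e^{-\phi/R^2}\mathrm{vol}\le R^{-2n}\int|\bar\partial g_R|^2_{\omega_R}e^{-\phi/R^2}\mathrm{vol}.$$
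By Lemma 2 and (7), the right side is at most $C\delta$ for large $R$, with $C$ independent of $\chi$.

Put $p_R=g_R-e_R$, and let $\delta\to0$ sufficiently slowly as $R\to\infty$. Then $p_R\circ\Phi_R\to p$ in $L^2_{\rm loc}$, and hence locally uniformly. Also $\int|p_R|^2e^{-\phi/R^2}\mathrm{vol}=O(R^{2n})$. The mean value inequality gives the bound on $K$. ∎

### Step 2: large polydiscs in $\mathcal L$

Apply Lemma 5 to $u_1,\dots,u_n$ and average over the finite group $\langle T\rangle$. This gives $T$-equivariant maps $F_R:\mathcal L\to\mathbb C^n$ with $F_R\Phi_R\to\mathrm{id}$.

The local inverses $\Phi_R(F_R\Phi_R)^{-1}$ agree on overlaps. For large $R$ they therefore define a right inverse $G_R$ of $F_R$ near any given compact subset of $\mathcal U$.

Embed $\mathcal L$ as a closed submanifold of an affine space, and apply Hartogs' theorem to the figure (8). For large $R$, this extends $G_R$ to any given $P_r$. Since $\mathcal U\cap P_r$ is connected, the extension agrees with the local inverses on any given compact subset of it, once $R$ is large. We obtain:

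* $F_RG_R=\mathrm{id}$, and $j_RG_R\to\mathrm{id}$ locally uniformly on $\mathcal U$;
* $G_RF_R=\mathrm{id}$ on $j_R^{-1}(K)$ for compact $K\subset\mathcal U$ and large $R$.

The identity theorem then shows that $G_R$ is $T$-equivariant.

From now on $F_k,G_k$ denote these maps for $R=2^k$. Put $g_k=F_{k+1}G_k$. Then $g_k$ tends to $g_\infty=\operatorname{diag}(2^{-\Delta_i})$ on compact subsets of $\mathcal U$, and hence of $\mathbb C^n$. Moreover $G_k=G_{k+1}g_k$.

Since $0<\Delta_i<2$, the origin is the only fixed point of $T$. So $g_k(0)=0$. By the Schwarz lemma there are $q<1$ and $k_0$ such that
$$g_k(P_r)\subset P_{qr}\qquad(r\le1,\ k\ge k_0).\tag{9}$$
In particular, the open sets $G_k(P_1)$ increase with $k$.

### Step 3: the polydiscs exhaust $\mathcal L$

We use an overconvergence argument. Put $O=G_{k_0}(P_1)$. For each compact $K\subset\mathcal L$, the two-constants theorem gives a compact $K'$ and $\tau\in(0,1)$ such that
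$$\|f\|_K\le\|f\|_O^\tau\,\|f\|_{K'}^{1-\tau}\qquad(f\in\mathcal O(\mathcal L)),\tag{10}$$
in supremum norms.

Fix $i$ and positive integers $M,N$. Apply Lemma 5 to all monomials of degree less than $N$. After composition with $G_k$, their approximants converge to them uniformly on $P_1$. So there is a linear combination $e_k$ of the approximants, with bounded coefficients, such that $(F_{k,i}^M-e_k)\circ G_k$ vanishes to order $N$ at $0$.

This function is bounded on $P_1$. By (9) and Lemma 5,
$$\|F_{k,i}^M-e_k\|_O=O(q^{Nk}),\qquad \|F_{k,i}^M-e_k\|_{K'}=O(2^{nMk}).$$
For $N$ large, (10) shows that $F_{k,i}^M-e_k$ is bounded on $K$. Since $\|e_k\|_K=O(2^{nk})$, we conclude that
$$\|F_{k,i}\|_K=O(2^{nk/M})\quad\text{for every $M$ and every compact $K$}.$$

On the other hand, $\|F_{k,i}\|_O=O(q^k)$ by (9). A second application of (10) shows that $F_k\to0$ on every compact subset of $\mathcal L$.

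Thus $G_kF_k$ is defined, for large $k$, on any relatively compact connected open set containing $O$. It is the identity there, because it is the identity on $O$. Therefore
$$\mathcal L=\bigcup_kG_k(P_1).\tag{11}$$

### Step 4: global coordinates

Fix $\Delta\in\{\Delta_1,\dots,\Delta_n\}$. Let $\mathcal H$ be the space of functions in the Hardy space $H^2(P_1)$ that satisfy $f\circ T=e^{\pi i\Delta}f$. Since $\Delta<2$, its monomials have weights $\Delta,\Delta+2,\Delta+4,\dots$. Let $\mathcal P$ be the finite-dimensional subspace of weight $\Delta$. Write $f=f'+f''$ with $f'\in\mathcal P$ and $f''\perp\mathcal P$.

The compact operators $A_kf=2^\Delta f\circ g_k$ converge in norm to $A_\infty f=2^\Delta f\circ g_\infty$. The limit is the identity on $\mathcal P$, and has norm at most $1/4$ on $\mathcal P^\perp$. Hence, for $k\ge k_1$ with $k_1$ large, $A_k$ preserves the cone $\|f''\|\le\|f'\|$. On this cone $\|(A_kf)'\|=(1+o(1))\|f'\|$.

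For $l>k_1$, consider the sequences with $f_l\in\mathcal P$ and $f_k=A_kf_{k+1}$ for $k_1\le k<l$. They lie in the cone and are parametrised linearly by $f'_{k_1}\in\mathcal P$. For fixed $k$, the map $f'_{k_1}\mapsto f_k$ is bounded independently of $l$.

By compactness and a diagonal argument, we can let $l\to\infty$. This gives a space $\mathcal V$ of infinite sequences $f_k=A_kf_{k+1}$, with $\dim\mathcal V=\dim\mathcal P$. Its nonzero elements satisfy
$$\|f_k\|=2^{o(k)}.\tag{12}$$
By (11), each sequence defines a function $f\in\mathcal O(\mathcal L)$ with $f_k=2^{-k\Delta}f\circ G_k$.

For a compact set $K$ in a conical chart, Step 2 gives an integer $m$ such that $\Phi_R(K)\subset G_{k+m}(P_{1/2})$ whenever $k$ is large and $2^{k-1}\le R\le2^k$. By (12), Lemma 4 therefore applies to $f$.

It follows that $f_k\to f_\infty$ on compact subsets of $\mathcal S$, and hence of $\mathbb C^n$. The limit is fixed by $A_\infty$, so it lies in $\mathcal P$. If $f_\infty=0$, then Lemma 4 gives $\|f_k\|=O(4^{-k})$, and (12) forces $f=0$. So $f\mapsto f_\infty$ is an isomorphism $\mathcal V\to\mathcal P$.

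Let $F:\mathcal L\to\mathbb C^n$ have as its components the preimages of $u_1,\dots,u_n$. It is $T$-equivariant, and $g_\infty^kFG_k\to\mathrm{id}$ uniformly on $P_2$. So for large $k$, the map $F$ is injective on $G_k(P_1)$, and its image contains $g_\infty^{-k}(P_{1/2})$. By (11), $F$ is a biholomorphism.

Put $G=F^{-1}$. Inverting the estimate of Lemma 4 gives, locally uniformly in conical charts,
$$G(R\sigma)=\Phi(R\sigma'),\qquad \sigma'=\sigma+O(R^{-2}).\tag{13}$$
In particular $j_RG(R\sigma)\to\sigma$.

### Step 5: uniqueness and the Poisson property

Let $a<2$, and let $b$ be an entire function on $\mathbb C^n$ with $b\circ T=e^{\pi ia}b$. Suppose that $R^{-a}b(Ru)$ converges locally uniformly on $\mathcal S$. By (8), $b$ contains only monomials of weight at most $a$. Their weights are congruent to $a$ modulo $2$. So $b$ is homogeneous of weight $a$, and equals its limit.

If $G'$ is another map as in Theorem B, apply this to the components of $FG'$. We get $FG'=\mathrm{id}$, which proves uniqueness. Equivariance under the cluster modular group follows from uniqueness.

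Finally, apply the same observation to $\{u_i\circ F,u_j\circ F\}\circ G$, with $a=\Delta_i+\Delta_j-2$. Conical charts are Poisson, so the limit is $\{u_i,u_j\}$. Hence $G$ is Poisson. ∎

## 6. Proof of Theorem C

### Classification of twistor curves

If $f(t+2\pi i)=T^2f(t)$, then $u=(-t)\cdot F(f(t))$ is a single-valued holomorphic function of $\epsilon=e^{-t}\in\mathbb C^*$. By (13), the asymptotic condition on $f$ says exactly that $u(\epsilon)\to\sigma$ as $\epsilon\to0$.

The curve is bounded on $\operatorname{Re}t<0$ exactly when $u_i=O(|\epsilon|^{\Delta_i})$ at infinity. This proves both classification statements. Since $\Delta_i<2$, it also proves the final uniqueness statement.

### The maps $X_r$

Let $r=\mathbb R_{>0}e^{-i\theta}$ be non-active. Then $i\theta\cdot\sigma$ lies in the interior of a cell $C_s$. Let $\gamma_j$, for $j\in s$, be the classes of the simples of its heart. For $\gamma=\sum m_j\gamma_j$ and $|\operatorname{Im}t-\theta|<\pi/2$, define
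$$X_{r,\gamma}(e^{-t})=\xi_{0,\gamma}\prod_jX^s_j\big(\exp f(t)\big)^{-m_j}.\tag{14}$$
Replacing $\theta$ by $\theta+2\pi$ applies $T^2$ to both $s$ and $f$. So (14) depends only on $r$.

The estimate (15) below shows that $\exp f$ meets the Zariski open torus of $s$. Hence these functions are meromorphic and not identically zero.

### (RH1)

After a small generic perturbation of $\sigma$, it suffices to compute the change of chart across one active ray, with class $\gamma$. On its clockwise side, $\gamma=\gamma_i$ is simple for a seed $s$. On the other side the seed is the mutation $s'$, with classes $-\gamma_i$ and $\gamma_j+[v_{ij}]_+\gamma_i$.

Exponentiating (1) gives
$$X_j^{s'}=X^s_j(X^s_i)^{[v_{ij}]_+}\big(1+(X^s_i)^{-1}\big)^{v_{ij}}.$$
We have $\xi_{0,\gamma}=-1$ and $v_{ij}=\langle\gamma_i,\gamma_j\rangle$. Substitution in (14) gives exactly the clockwise jump (2).

### (RH2)

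Put $\dot Z=dZ(u'(0))$. The central charge of $t\cdot u(\epsilon)$ is $Z/\epsilon+\dot Z+O(\epsilon)$.

Fix $\theta_1\in[\theta-\pi/2,\theta+\pi/2]$ and a conical chart at $i\theta_1\cdot\sigma$. Take a non-active ray $r'$ close to $\mathbb R_{>0}e^{-i\theta_1}$. For $\operatorname{Im}t$ near $\theta_1$, the estimates (7) and (13) give
$$X_{r',\gamma}(\epsilon)=\xi_{0,\gamma}\exp\big(-Z(\gamma)/\epsilon-\dot Z(\gamma)+O(\epsilon)\big).\tag{15}$$

Since $r$ is non-active, each active ray between $r'$ and $r$ makes an angle at most $\pi/2-\delta$ with $\epsilon$, for some $\delta>0$. Inductively, every factor in the corresponding maps (2) is $1+O(e^{-c/|\epsilon|})$. So (15) also holds for $X_r$. Finitely many choices of $\theta_1$ cover the closed interval, which proves (RH2) on the whole half-plane.

### (RH3)

A bounded twistor curve is a holomorphic function of $e^{t/(h+2)}$ at $0$. Each function (14) is then a nonzero meromorphic function of this variable. This gives (RH3), and completes the proof of parts 2 and 3.

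### Arbitrary constant terms

Given $\xi$, choose $\dot u\in\mathbb C^n$ with $\xi=\xi_0e^{-dZ(\dot u)}$. This is possible because central charges are local coordinates. In the coordinates $u_i$, put
$$u(\epsilon)=\sigma+\dot u\,\frac{\epsilon}{1-\epsilon}.$$
This function is holomorphic at $0$ and $\infty$. The arguments above apply to it, except that the resulting maps may have an essential singularity at $\epsilon=1$. We remove it by a small perturbation.

On $0<|\epsilon-1|<1$, take the principal branch of $t$. Choose a cluster torus, with seed $s$, that meets the curve $\exp G(t\cdot u)$. It contains the image of all but a discrete set of points. So it contains the image of some circle $C$ centred at $1$.

Let $\mathcal W$ be the Wiener algebra of $C$. Let $\mathcal W_+$ consist of its elements that extend holomorphically inside $C$. Let $\mathcal W_-$ consist of those that extend holomorphically outside $C$, including at $\infty$, and vanish to second order at $\epsilon=0$.

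For small $v\in\mathcal W_-^n$ put
$$\Psi(v)=X^s\big(\exp G(t\cdot(u+v))\big)\big|_C\in\mathcal W^n.$$
This is a holomorphic map. Its derivative at $0$ is multiplication by an invertible matrix function $M$, since $\exp\circ\,G$ is a local biholomorphism.

By the Fredholm theorem for Toeplitz operators, $M\mathcal W_-^n+\mathcal W_+^n$ is closed and has finite codimension in $\mathcal W^n$. Laurent polynomials in $\epsilon-1$ are dense, so it has a complement $\Pi$ consisting of Laurent polynomials. The map
$$(v,g)\mapsto\Psi(v)-g,\qquad g\in\mathcal W_+^n+\Pi,$$
is then a submersion at $(0,0)$. Its image contains an open set, and hence a Laurent polynomial. For the corresponding $v$, the function $\Psi(v)$ extends meromorphically inside $C$.

Thus $\exp G(t\cdot(u+v))$ continues meromorphically across the disc on the principal sheet. Applying powers of $T^2$ continues it on all sheets. The map $u+v$ has the same $1$-jet as $u$ at $0$, and is holomorphic at $\infty$. So (14) defines meromorphic maps satisfying (RH1)–(RH3) with constant term $\xi$. ∎
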